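\documentclass{article}
\usepackage{fullpage,parskip,amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algo}{Algorithm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ball}{\mathcal{B}}
\newcommand{\Cube}{\mathcal{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Big Steps, Replayed Little Steps:\\ Deterministic Convex Optimization to High Accuracy with Optimal Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that minimizes a $1$-Lipschitz convex function over the unit ball of $\R^d$ to accuracy $\epsilon\le 1/d$ with $O(d\log(1/\epsilon))$ bits of memory, which is optimal, and $d^{O(\sqrt d)}\log(1/\epsilon)$ subgradient queries. With this much memory, the previous deterministic bounds were $O(1/\epsilon^2)$ and $(C\log(1/\epsilon))^d$. Blanchard, Zhang and Jaillet, who proved the second bound, asked whether the power $d$ is necessary. For convex optimization we show that it can be replaced by $1$, the smallest possible power. More generally, for every $p\le\sqrt d$ we use $O((d^2/p^2)\log(1/\epsilon))$ bits and $d^{O(p)}\log(1/\epsilon)$ queries. Function values alone suffice, at the price of one more logarithmic factor in the number of queries. The algorithm is a Big-Step-Little-Step recursion in which each run of little steps is replaced by one linear solve. The coefficients of that solve are never stored. They are recovered by repeating earlier queries.
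\end{abstract}

\section{Introduction}

Minimizing a $1$-Lipschitz convex function over the unit ball is a basic test of what first-order methods can do. For accuracy $\epsilon\le 1/d$, it requires $\Omega(d\log(1/\epsilon))$ queries \cite{NY83} and $\Omega(d\log(1/\epsilon))$ bits of memory \cite{WS19}. Cutting-plane methods meet the first bound but keep a $d\times d$ matrix. The subgradient method meets the second but makes $O(1/\epsilon^2)$ queries. Woodworth and Srebro \cite{WS19} asked what deterministic algorithms can achieve between these extremes, and singled out optimal memory as a particularly important case.

Blanchard, Zhang and Jaillet \cite{BZJ23b} gave the first intermediate algorithms. For $1\le p\le d$, their recursive cutting-plane method uses
\begin{equation}\label{eq:bzj}
O\Big(\frac{d^2}{p}\log\frac1\epsilon\Big)\text{ bits}\qquad\text{and}\qquad O\Big(\Big(C\frac dp\log\frac1\epsilon\Big)^{p}\Big)\text{ queries}.
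\end{equation}
At optimal memory this is $(C\log(1/\epsilon))^d$ queries, and they left open whether such a dependence on $\epsilon$ is necessary. Our question is therefore \emph{whether a deterministic method with optimal memory can have a query complexity whose exponent in $\log(1/\epsilon)$ is independent of the dimension}. We show that it can, with exponent one and a leading factor that is subexponential in $d$.

Our starting point is the Big-Step-Little-Step (BSLS) method of Kelner, Marsden, Sharan, Sidford, Valiant and Yuan \cite{BSLS}. It minimizes a sum of $m$ non-interacting smooth functions that live at different scales. A big step makes progress on a flat component, and recursively organized little steps repair the damage to the steeper components. The decomposition is never stored, and the costs of the levels multiply. We show that every convex function admits such a recursion with $O(\sqrt d)$ levels, each of which multiplies the cost by $\mathrm{poly}(d)$, whatever the accuracy.

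\subsection{Setup and overview}

\begin{definition}\label{def:problem}
In the \textbf{memory-limited convex optimization problem}, $f:\R^d\to\R$ is convex and $1$-Lipschitz, and $|f(0)|\le1$. The goal is to find a point $y$ in the Euclidean unit ball $\Ball$ with $f(y)\le f^\star+\epsilon$, where $f^\star=\min_{\Ball}f$. A query returns the value and a subgradient of $f$ at a chosen point. Following \cite{WS19}, an algorithm \emph{uses $M$ bits} if its state between queries has $M$ bits. Queries and the output are functions of this state.

The oracle is \emph{consistent} if it returns the same subgradient whenever a point is queried again.
\end{definition}

Consistency is also assumed in the setup of \cite{BZJ23b}, while \cite{WS19} allows any valid subgradient at every query. Our main theorem covers both conventions.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $\epsilon\le1/d$, and let $1\le p\le\sqrt d$ be an integer. The problem in Definition~\ref{def:problem} can be solved deterministically with $O\big(\frac{d^2}{p^2}\log\frac1\epsilon\big)$ bits and either
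\begin{enumerate}[label=(\alph*)]
\item $d^{O(p)}\log(1/\epsilon)$ queries to a consistent oracle, or
\item $d^{O(p)}\log^2(1/\epsilon)$ queries, using only the function values.
\end{enumerate}
All implied constants are absolute.
\end{theorem}

\begin{remark}
We comment on the strength and the limits of this result.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item For $p=\lfloor\sqrt d\rfloor$, the memory is optimal up to an absolute constant. The query bound in part (a) is then optimal up to a factor that depends only on $d$.
\item At optimal memory, we improve on the subgradient method as soon as $\log(1/\epsilon)\ge C\sqrt d\log d$. The bound \eqref{eq:bzj} needs $\log(1/\epsilon)=\Omega(d\log d)$.
\item Let $\log(1/\epsilon)=d^\gamma$ for a constant $0<\gamma<1$. Taking $p\approx\min\{\sqrt d,\,d^\gamma/\log^2d\}$ gives $\epsilon^{-o(1)}$ queries with $\tilde O(d^{\max\{1+\gamma,\,2-\gamma\}})$ bits, which is polynomially less than $d^2$. In this range, \eqref{eq:bzj} improves on $1/\epsilon^2$ only with $\Omega(d^2\log d)$ bits.
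\item The method of \cite{BZJ23b} also solves the more general feasibility problem. We answer their question for convex optimization, and not for feasibility.
\end{enumerate}
\end{remark}

\subsection{Approach and results}

It is enough to find coordinates in which a sublevel set of $f$ is reasonably round. Written out, such a change of coordinates takes $d^2L$ bits, where $L\approx\log(1/\epsilon)$. We represent it implicitly.

\subsubsection*{Little steps by replay}

Suppose the coordinates are split into blocks $J_1,\dots,J_m$, ordered from steep to flat. A big step in the block $J_j$ usually leaves the sublevel set. As in BSLS, we repair it by adjusting $J_{j-1}$, then $J_{j-2}$, and so on down to $J_1$. In BSLS each repair is iterative. This costs a logarithmic factor per level, and \eqref{eq:bzj} has the power $p$ for a similar reason.

We avoid these factors by using subgradients as equations. The repair of $J_i$ makes the step orthogonal to $|J_i|$ well-chosen subgradients, which takes one linear solve at any accuracy. These subgradients are too large to store, so we query them again whenever they are needed. Each query point is itself a stored big step at level $i$, which we call a \emph{probe}, followed by its recursive repair.

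\subsubsection*{Why the memory is small}

We choose $O(p)$ levels so that each contains at most $\lceil d/p\rceil$ coordinates and spans $O(L/p)$ bits of scale. A probe then has $O(d/p)$ nonzero entries of $O(L/p)$ bits each. All its other digits are supplied by the repair. The $d$ probes therefore take $O(d^2L/p^2)$ bits. Nested repairs work on disjoint blocks, so the entire call stack holds only $O(d)$ numbers.

To state the result, let $\Cube=[-1,1]^d$. A \emph{word} is an integer multiple of $2^{-O(L)}$ of absolute value at most $2^{O(L)}$. Let $S$ be an origin-symmetric convex body with
\[
2^{-L}\Cube\subseteq S\subseteq\Cube,
\]
and let $\|\cdot\|$ and $\|\cdot\|_*$ be its norm and the dual norm. A \emph{norm oracle} for $S$ is a fixed map that sends each word vector $u$ to one of two kinds of answer:
\[
\textsc{inside},\text{ in which case }\|u\|\le1;\qquad\text{or a word vector }g\text{ with }\|g\|_*\le1\text{ and }\ip gu\ge\tfrac12 .
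\]

\begin{theorem}[Implicit rounding]\label{thm:round}
Let $1\le p\le\sqrt d$, and let $\beta$ be a power of two with $16d\le\beta\le2^{L/p}$. Given a norm oracle for $S$, a deterministic algorithm computes a description of a word matrix $B$ such that
\[
B\Cube\subseteq S\subseteq\beta^{12p}B\Cube .
\]
It makes $d^{O(p)}L/\log\beta$ oracle calls and uses $O(d^2L/p^2)$ bits, including the description. Given the description and a word vector $z$, one can compute $Bz$ and $B^\top z$ exactly with $d^{O(p)}$ calls and $O(dL)$ further bits.
\end{theorem}

We prove Theorem~\ref{thm:round} in Section~\ref{sec:round}. In Section~\ref{sec:opt} we apply it to symmetrized sublevel sets and obtain Theorem~\ref{thm:main}(a). In Section~\ref{sec:values} we build a consistent oracle from function values, which gives part (b).

\subsection{Prior work}

\textbf{Algorithms with limited memory.} The closest work is \cite{BZJ23b}. It also recurses over blocks of coordinates, and it keeps the call stack small by letting each level work on its own block. Its blocks are fixed in advance, and each level runs a complete cutting-plane method. Our blocks follow the scales of the function, as the levels of BSLS \cite{BSLS} do. This choice is responsible for the improvement from $1/p$ to $1/p^2$.

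\textbf{Lower bounds.} Marsden, Sharan, Sidford and Valiant \cite{MSSV22} showed that optimal memory and optimal query complexity cannot be achieved together. Their tradeoff was strengthened in \cite{BZJ23a,CP23}. Recently, Menart, Nikolov and Shamir \cite{MNS26} showed that $M$ bits force $\tilde\Omega(d^2/\sqrt M)$ queries, and $\tilde\Omega(\min\{d^{1.6},d^{8/3}/M^{2/3}\})$ queries for deterministic algorithms. Some loss in $d$ is thus unavoidable.

More is known for feasibility problems. Blanchard \cite{Bla24} proved that gradient descent is essentially optimal at linear memory when $\epsilon\ge e^{-d^{o(1)}}$, in a model where the oracle may vary with the iteration. Yu and Blanchard \cite{YB26} study exponential tradeoffs for feasibility at high accuracy.

\textbf{Tools.} We select subgradients by determinant-increasing exchanges, as in Lenstra's rounding \cite{Len83} and in barycentric spanners \cite{AK08}. We solve linear systems in small space by combining the classical trace formulas \cite{Csa76} with Chinese remaindering. See \cite{LNY25} for fast linear-space solvers. The symmetrized sets in Section~\ref{sec:opt} are the Macbeath regions of convex geometry. Section~\ref{sec:values} is a finite version of lexicographic differentiation \cite{Nes05}, and \cite{LSV18} gives a randomized counterpart.

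\subsection{Implications and future directions}

Theorem~\ref{thm:main} shows that, in each fixed dimension, restricting a deterministic method to optimal memory costs only a constant factor in queries. Two questions remain.

\textbf{Dependence on the dimension.} We do not know whether $d^{O(\sqrt d)}$ can be reduced to a polynomial. In particular, we do not resolve Question~2 of \cite{WS19}, which asks for polynomially many queries with nearly linear memory when $\log(1/\epsilon)=d^{o(1)}$. The constants in our exponents are large and have not been optimized.

\textbf{Feasibility.} Our algorithm always knows an interior point of the set that it is rounding. A feasibility problem provides no such point, and we do not know whether replay helps there.

\subsection{General notation}

We write $|\cdot|_1$, $|\cdot|_2$ and $|\cdot|_\infty$ for the usual norms, and $e_c$ for a coordinate vector. For $I\subseteq[d]=\{1,\dots,d\}$, we identify $\R^I$ with the vectors in $\R^d$ supported on $I$. Logarithms are in base two.

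\section{Replayed BSLS algorithm for rounding a norm}\label{sec:round}

In this section we describe the algorithm and prove Theorem~\ref{thm:round}. Set
\[
k=\lceil d/p\rceil,\qquad q=\beta^2\,2^{\lceil L/p\rceil},\qquad \eta=2^{-C_0L},
\]
where $C_0$ is a large absolute constant. Note that $d$, $\beta$ and $q$ are all at most $2^{O(L/p)}$. We write $\lfloor\cdot\rceil$ for entrywise rounding to a multiple of $\eta$, with a fixed rule for ties.

Call a quantity \emph{negligible} if its absolute value is at most $2^{O(L)}\eta$, with an implied constant that does not depend on $C_0$. We compare negligible quantities only with thresholds of size at least $2^{-O(L)}$ that are also independent of $C_0$. We can therefore fix $C_0$ last.

\subsection{The algorithm}

Level $j$ has a set $I_j$ of remaining coordinates and a scale $\rho_j$. Initially $I_1=[d]$ and $\rho_1=2^{-L}$. The level selects a block $J_j\subseteq I_j$, possibly empty, and sets $I_{j+1}=I_j\setminus J_j$. It also determines a word matrix $R_j:\R^{I_{j+1}}\to\R^{J_j}$, which is never stored.

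The \emph{repair map} $E_j:\R^{I_j}\to\R^d$ and its finite-precision version $\hat E_j$ are defined by
\[
E_1=\hat E_1=\mathrm{id},\qquad E_{j+1}v=E_j(v-R_jv),\qquad \hat E_{j+1}v=\hat E_j\big(v-\lfloor R_jv\rceil\big).
\]
Both maps leave the coordinates in $I_j$ unchanged and fill in the blocks $J_{j-1},\dots,J_1$, in that order. The map $E_j$ is linear.

A vector $\xi\in\R^{I_j}$ is a \emph{probe} if the oracle answers $\hat E_j\xi$ with a vector, which we denote by $g(\xi)$. The \emph{probe row} of $\xi$ is the vector $h(\xi)\in\R^{I_j}$ with entries
\[
h(\xi)_c=\ip{g(\xi)}{\hat E_je_c}.
\]
The \emph{box rows} are the vectors $e_c/(q\rho_j)$ for $c\in I_j$.

\begin{algo}[Construction of level $j$]\label{alg:level}
Maintain an invertible matrix $W$ with columns indexed by $I_j$. Initially its rows are the box rows. A probe row is stored only through its probe. If $W$ has fewer than $k$ probe rows, all its rows are \emph{eligible}. Otherwise only its probe rows are eligible.

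To \emph{test} row $a$, let $w$ be column $a$ of $W^{-1}$ and proceed as follows.
\begin{enumerate}
\item If $|w_c|>\beta q\rho_j$ for some $c$, replace row $a$ by the box row of $c$.
\item Otherwise, let $\xi$ be $w/\beta$ rounded toward zero to multiples of $\rho_j/\beta$, and query $\hat E_j\xi$. If the answer is \textsc{inside}, the row \emph{passes}. If not, replace the row by $h(\xi)$.
\end{enumerate}
Test the eligible rows, starting over after each replacement, until all of them pass.

Let $J_j$ be the set of coordinates in $I_j$ whose box row is absent from the final matrix. Write the matrix of probe rows as $(H_j\ \ H_j')$, with columns indexed by $J_j$ and $I_{j+1}$. Then $H_j$ is square and invertible. Define
\[
R_j=\lfloor H_j^{-1}H_j'\rceil,\qquad
\rho_{j+1}=\begin{cases}\rho_j/\beta^2&\text{if }|J_j|=k\quad(\text{the level is \emph{full}}),\\ q\rho_j/\beta^2&\text{if }|J_j|<k.\end{cases}
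\]
\end{algo}

We construct levels until no coordinates remain. We will prove that every level satisfies the invariant
\begin{equation}\label{eq:inv}
2^{-3L}\le\rho_j\le1,\qquad \|E_je_c\|\le1/\rho_j\quad\text{for all }c\in I_j .
\end{equation}
It holds for $j=1$ because $2^{-L}\Cube\subseteq S$.

\subsection{Effect of finite precision}

\begin{lemma}\label{lem:prec}
Suppose that \eqref{eq:inv} holds for levels $1,\dots,j$. Then for every $w\in\R^{I_j}$ and every probe $\xi$ of level $j$:
\begin{enumerate}[label=(\alph*)]
\item $|w|_\infty\le\|E_jw\|\le|w|_1/\rho_j$;
\item $\|\hat E_jw-E_jw\|\le d\,2^{3L}\eta$;
\item $|\ip{h(\xi)}w-\ip{g(\xi)}{E_jw}|\le d^22^{3L}\eta\,\|E_jw\|$, and $|h(\xi)|_\infty\le2/\rho_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The vector $E_jw$ agrees with $w$ on $I_j$, and $S\subseteq\Cube$. This gives the lower bound. The upper bound follows from \eqref{eq:inv}.

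(b) Unrolling the definitions gives $\hat E_jw-E_jw=\sum_{i<j}E_ir_i$, where $r_i\in\R^{J_i}$ is the rounding error made in block $i$. Since $\sum_i|r_i|_1\le d\eta$, the claim follows from (a).

(c) By (b), each entry of $h(\xi)$ is within $d\,2^{3L}\eta$ of $\ip{g(\xi)}{E_je_c}$. The first claim follows because $|w|_1\le d\|E_jw\|$. The second follows from \eqref{eq:inv}.
\end{proof}

By (a) and (b), $\hat E_j$ sends word vectors to word vectors, with a word length that does not grow with $j$. Probe rows are therefore word vectors as well.

\subsection{Progress of one level}

\begin{lemma}\label{lem:level}
Every level satisfies \eqref{eq:inv}, and the following statements hold.
\begin{enumerate}[label=(\alph*)]
\item Algorithm~\ref{alg:level} stops after $O(dL/\log\beta)$ replacements.
\item Every column $w$ of $H_j^{-1}$ satisfies $\|E_jw\|\le2\beta$.
\item Every probe created by the algorithm can be stored in $O(dL/p^2)$ bits.
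\item The number $m$ of levels is at most $4p+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume \eqref{eq:inv} for levels $1,\dots,j$, and write $\rho=\rho_j$.

\emph{The outcome of a test.} Replacing row $a$ by a vector $h$ multiplies $\det W$ by $\ip hw$. In step 1 this factor exceeds $\beta$ in absolute value. In step 2, Lemma~\ref{lem:prec}(a) gives
\[
\|E_j(\xi-w/\beta)\|\le d/\beta\le1/16,\qquad \|E_jw/\beta\|\le dq .
\]
If the answer is \textsc{inside}, then $\|E_jw\|\le2\beta$ by Lemma~\ref{lem:prec}(b). Otherwise, Lemma~\ref{lem:prec}(b,c) shows that $\ip{h(\xi)}{w/\beta}$ is at least $1/2-1/16$, up to a negligible error. Hence every replacement keeps $W$ invertible and multiplies $|\det W|$ by at least $\beta/4\ge\sqrt\beta$.

\emph{Part (a).} There are never more than $k$ probe rows, and each has Euclidean length at most $2\sqrt d/\rho$. By Hadamard's inequality, $|\det W|$ never exceeds its initial value by more than a factor of $(2\sqrt d\,q)^k\le q^{2k}$. So there are at most $4k\log q/\log\beta$ replacements.

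\emph{Part (b).} The columns of $H_j^{-1}$ are the columns of the final $W^{-1}$ that belong to probe rows. All these rows passed their tests.

\emph{Part (c).} Column $a$ of $W^{-1}$ vanishes at the coordinate of every box row other than row $a$. If row $a$ is eligible, this column therefore has at most $k$ nonzero entries, and so does $\xi$. Each entry of $\xi$ is $\rho/\beta$ times an integer of absolute value at most $\beta q$. This integer and its index take $O(L/p)$ bits.

\emph{The invariant.} Suppose that $I_{j+1}$ is nonempty. For $c\in I_{j+1}$, let $v_c=e_c-H_j^{-1}H_j'e_c$. By (b) and Lemma~\ref{lem:prec}(c),
\[
\|E_jv_c\|\le\frac1\rho+k\cdot2\beta\cdot\frac2\rho\le\frac{\beta^2}{2\rho}.
\]
With Lemma~\ref{lem:prec}(a), this also shows that the entries of $R_j$ are words. If the level is not full, the box row of $c$ passed its test. Its column is $q\rho\,v_c$, so
\[
\|E_jv_c\|\le\frac{2\beta}{q\rho}\le\frac{\beta^2}{2q\rho}.
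\]
In both cases $\|E_jv_c\|\le1/(2\rho_{j+1})$. Moreover $\|E_{j+1}e_c-E_jv_c\|\le k\eta/\rho$, which is negligible. Thus
\[
1\le\|E_{j+1}e_c\|\le1/\rho_{j+1},
\]
and in particular $\rho_{j+1}\le1$. At most $d/k\le p$ levels are full, and only full levels decrease the scale. Hence $\rho_{j+1}\ge2^{-L}\beta^{-2p}\ge2^{-3L}$. This proves \eqref{eq:inv} for level $j+1$.

\emph{Part (d).} If $n$ of the levels before level $j$ are not full, then $1\ge\rho_j\ge2^{-3L}2^{nL/p}$. So $n\le3p$ and $j\le4p+1$.
\end{proof}

\subsection{The cost of replay}

Between computations we keep only the blocks, the scales and the probes.

\begin{lemma}\label{lem:cost}
From this data, one can evaluate $\hat E_j$ on a word vector, or compute an entry of a probe row, with $d^{O(j)}$ oracle calls and $O(d)$ words of workspace.
\end{lemma}

\begin{proof}
We use three mutually recursive procedures.
\begin{itemize}[leftmargin=*]
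\item $\textsc{Repair}_j(w)$ computes $\hat E_jw$. For $i=j-1,\dots,1$, it fills in the coordinates in $J_i$, fetching the entries of $R_i$ one at a time from $\textsc{Entry}_i$. It reads its input in place.
\item $\textsc{Entry}_i$ computes one entry of $R_i$ by Cramer's rule and rounds it. It evaluates the two determinants, of order $|J_i|$, by Lemma~\ref{lem:det}. It fetches their entries from $\textsc{Row}_i$.
\item $\textsc{Row}_i(\xi,c)$ computes $h(\xi)_c=\sum_{t\in[d]}g(\xi)_t\,(\hat E_ie_c)_t$ term by term. For each $t$, it runs $\textsc{Repair}_i(\xi)$, queries the oracle, and keeps only coordinate $t$ of the answer. It then runs $\textsc{Repair}_i(e_c)$ and keeps only coordinate $t$ of the result.
\end{itemize}
The oracle is a fixed map and all rounding is deterministic. By induction on $i$, repeated calls to these procedures return exactly the same values, as Lemma~\ref{lem:det} requires.

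\emph{Queries.} Let $T_j$ bound the number of oracle calls made by $\textsc{Repair}_i$ for all $i\le j$, so that $T_1=0$. A repair fetches at most $d^2$ entries. Each entry needs $O(d^5)$ calls to \textsc{Row}. Each of these makes $2d$ repairs and $d$ further oracle calls. Hence $T_{j+1}\le O(d^8)(T_j+1)$, and $T_j\le d^{O(j)}$.

\emph{Memory.} Let $n_j=|J_1|+\dots+|J_{j-1}|$. Let $X_j$ be the workspace of $\textsc{Repair}_j$ in words, not counting its input. While this procedure waits for $\textsc{Entry}_i$, it holds only the coordinates in $J_i\cup\dots\cup J_{j-1}$ and $O(1)$ other words. While $\textsc{Entry}_i$ and $\textsc{Row}_i$ wait for $\textsc{Repair}_i$, they hold $O(|J_i|)$ words. The input of that inner repair is a stored probe or a coordinate vector, so an index specifies it.

These calls occur only when $1\le|J_i|\le n_j-n_i$. So, for an absolute constant $C_1$,
\[
X_j\le\max_{i<j}\big\{C_1(n_j-n_i)+X_i\big\}.
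\]
It follows that $X_j\le C_1n_j+O(1)=O(d)$. One shared buffer of $O(d)$ words serves all the oracle calls.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:round}}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
The levels end with $d$ probes in total. List them level by level, and let $g_1,\dots,g_d$ be the corresponding oracle answers. If probe $a$ belongs to level $j$, let $w_a$ be the matching column of $H_j^{-1}$, and put
\[
b_a=\hat E_j\lfloor w_a\rceil,\qquad B=\beta^{-2}(b_1\ \cdots\ b_d).
\]
By Lemma~\ref{lem:prec}, $\|b_a-E_jw_a\|$ is negligible. Lemma~\ref{lem:level}(b) then gives $\|b_a\|\le3\beta$. Hence $\|Bz\|\le(3d/\beta)|z|_\infty\le|z|_\infty$, which means that $B\Cube\subseteq S$.

For the other inclusion, consider the matrix $N_{aa'}=\ip{g_a}{b_{a'}}$. Let probe $a$ have level $j$, and let probe $a'$ have level $i$.
\begin{itemize}[leftmargin=*]
\item If $i<j$, then $|N_{aa'}|\le3\beta$.
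\item If $i=j$, then Lemma~\ref{lem:prec}(c) shows that $N_{aa'}$ differs negligibly from the corresponding entry of $H_jH_j^{-1}=\mathrm{Id}$.
\item If $i>j$, then $E_iw_{a'}=E_j(v-R_jv)$, where $v$ is the restriction of $E_iw_{a'}$ to $I_{j+1}$. In particular $|v|_\infty\le2\beta$. The vector
\[
(H_j\ \ H_j')(v-R_jv)=H_j\big(H_j^{-1}H_j'-R_j\big)v
\]
has negligible entries. By Lemma~\ref{lem:prec}(c), $N_{aa'}$ is negligible.
\end{itemize}
Thus $N$ differs negligibly from $\mathrm{Id}+A$, where $A$ is strictly block lower triangular. We have $A^m=0$, and the $\ell_\infty$ operator norm of $A$ is at most $3\beta d\le\beta^2/4$. Summing the finite geometric series shows that $(\mathrm{Id}+A)^{-1}$ has norm at most $\beta^{2m}/2$.

Since $\beta^{2m}\le\beta^{10p}\le2^{10L}$, the negligible perturbation leaves $N$ invertible, and $N^{-1}$ has norm at most $\beta^{10p}$. Using $\|g_a\|_*\le1$, we obtain
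\[
|z|_\infty\le\beta^{10p}|Nz|_\infty\le\beta^{10p+2}\|Bz\|\le\beta^{12p}\|Bz\| .
\]
So $B$ is invertible and $S\subseteq\beta^{12p}B\Cube$.

It remains to count resources. By Lemma~\ref{lem:level}(c), the probes take $O(d^2L/p^2)$ bits. Everything else takes $O(dL)$ bits, which is no more because $p\le\sqrt d$.

A test computes the entries of a column of $W^{-1}$ one at a time by Cramer's rule, and compares or rounds each exact entry before computing the next. By Lemmas~\ref{lem:cost} and~\ref{lem:det}, it uses $d^{O(p)}$ oracle calls and $O(d)$ words. Lemma~\ref{lem:level}(a,d) bounds the number of tests by $\mathrm{poly}(d)\,L/\log\beta$. A column of $B$ is computed in the same way, and products with $B$ or $B^\top$ are formed one column at a time.
\end{proof}

\section{Replayed BSLS algorithm for convex optimization}\label{sec:opt}

We now prove Theorem~\ref{thm:main}(a). If $\epsilon\ge d^{-p}$, the projected subgradient method with rounded iterates already uses $O(d\log(1/\epsilon))$ bits and $O(\epsilon^{-2})=d^{O(p)}$ queries (see \cite{WS19}). So assume that $\epsilon<d^{-p}$.

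Let $\lambda=\lceil\log(1/\epsilon)\rceil$, and let $\beta$ be the least power of two that is at least $\max\{16d,\,2^{\lambda/d^2}\}$. Put
\[
\delta=2^{-\lambda-3},\qquad \Gamma=\beta^{12p},\qquad D=\beta^3\Gamma,\qquad \nu=\frac{\delta^3}{64D\Gamma},\qquad L=2\log\frac1\delta+p\log\beta .
\]
Since $p\log d<\lambda$, the quantities $L$, $\log D$ and $\log(1/\nu)$ are all $O(\lambda)$. Also $L/\log\beta=O(d^2)$.

Besides function values, the algorithm uses only a fixed map that sends each word vector $y\in\Ball$ to a word vector $s(y)$ with
\begin{equation}\label{eq:sub}
f(y')\ge f(y)+\ip{s(y)}{y'-y}-\nu\qquad\text{for all }y'\in\Ball .
\end{equation}
Rounding the answers of a consistent oracle gives such a map.

\subsection{Rounding a symmetrized sublevel set}

Call $s$ a \emph{cut for $Q\subseteq\Ball$ at $y$} if $|s|_2\ge\delta/4$ and $\ip s{y'-y}\le\nu$ for all $y'\in Q$. Cuts arise in two ways.
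\begin{itemize}[leftmargin=*]
\item If $y\notin\Ball$, then $s=y$ is a cut.
\item If $y\in\Ball$, $f(y)\ge f^\star+\delta$, and $f\le f(y)$ on $Q$, then $s(y)$ is a cut. Indeed, applying \eqref{eq:sub} at a minimizer gives $2|s(y)|_2\ge\delta-\nu$.
\end{itemize}

Fix a word $\tau\ge f^\star+\delta$ and a word vector $x$, and define
\[
K=\{y\in\Ball:f(y)\le\tau\},\qquad S(x)=(K-x)\cap(x-K)\subseteq\Ball .
\]
Every word vector outside $K$ comes with a cut for $K$.

\begin{lemma}\label{lem:oracle}
If $\delta^2\Ball\subseteq S(x)$, then $2^{-L}\Cube\subseteq S(x)\subseteq\Cube$, and a norm oracle for $S(x)$ can be implemented with $O(1)$ queries per call.
\end{lemma}

\begin{proof}
The inclusions follow from the choice of $L$. Consider an input $u$. If $|u_c|>1$ for some $c$, return $\mathrm{sign}(u_c)e_c$ for the first such $c$. If both $x+u$ and $x-u$ lie in $K$, return \textsc{inside}.

Otherwise, suppose that $x+u\notin K$; the other case is symmetric. Let $s$ be the cut at $x+u$. Then
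\[
10\nu\le\delta^2|s|_2\le\|s\|_*\le\ip su+\nu ,
\]
so $\|s\|_*\le\frac{10}9\ip su$. The vector $3s/(4\ip su)$ has dual norm at most $5/6$, and its inner product with $u$ is $3/4$. Return it rounded to multiples of $2^{-L}$. The rounding changes each of these two quantities by at most $d\,2^{-L}\le1/16$.
\end{proof}

In this situation Theorem~\ref{thm:round} gives, in $d^{O(p)}$ queries, a matrix $B$ with $B\Cube\subseteq S(x)\subseteq\Gamma B\Cube$. We work in the coordinates $y=x+Bz$. In them, $K$ becomes a convex set $K'\supseteq\Cube$.

Let $s$ be a cut for $Q$ at $x+Bz$, and put $t=B^\top s$. Then $|t|_1\ge\delta^2|s|_2/\Gamma\ge16D\nu$. Writing $Q'=B^{-1}(Q-x)$, we obtain
\begin{equation}\label{eq:valid}
t\ne0,\qquad \ip t{z'-z}\le\frac{|t|_1}{16D}\quad\text{for all }z'\in Q'.
\end{equation}

\subsection{Searching in the new coordinates}

We use two known algorithms as black boxes. The first is gradient descent and the second is a finite-precision version of Vaidya's method.

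\begin{theorem}[{\cite[Section 3]{BZJ23b}}]\label{thm:known}
Let $\theta\le1/\sqrt d$. Suppose that a convex subset of $\Cube$ contains a ball of radius $\theta$ and is given by a separation oracle. A deterministic algorithm can query a point of this set using either
\begin{enumerate}[label=(\roman*)]
\item $O(d\log(1/\theta))$ bits and $O(d/\theta^2)$ calls, or
\item $O(d^2\log(1/\theta))$ bits and $O(d\log(1/\theta))$ calls.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:search}
There is a deterministic procedure \textsc{Search} that uses $O(d\lambda)$ bits and proposes at most $d^{O(p)}\lambda$ points $z\in\frac1{4D}\mathbb Z^d\cap2D\Cube$, receiving a reply $t$ to each. If $Q'\supseteq z_0+D^{-1}\Cube$ for some $z_0\in D\Cube$, then not all the replies can satisfy \eqref{eq:valid}.
\end{lemma}

\begin{proof}
Run an algorithm from Theorem~\ref{thm:known} on the cube $2D\Cube$, with $\theta=1/(4D^2)$. Stop it when it exhausts its resource bounds or receives the reply $0$.

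If $2^{\lambda/d^2}\le16d$, use algorithm (i). In this case $\beta<32d$, so it makes $d^{O(p)}$ calls and uses $O(d\lambda)$ bits. Otherwise, use algorithm (ii). In this case $\log(1/\theta)=O(p\lambda/d^2)$, so it makes $O(\lambda)$ calls and uses $O(p\lambda)$ bits.

When the algorithm queries $\tilde z$, propose a nearest grid point $z$, and use the reply $t$ as the normal of a separating hyperplane. Suppose that \eqref{eq:valid} holds. Then every $z'\in z_0+(2D)^{-1}\Cube$ satisfies
\[
\ip t{z'-\tilde z}\le\Big(\frac1{16D}-\frac1{2D}+\frac1{4D}\Big)|t|_1<0 .
\]
So the reply strictly separates $\tilde z$ from this smaller cube. If all replies did so, the algorithm would never query a point of that cube, contradicting Theorem~\ref{thm:known}.
\end{proof}

\subsection{Progress of one phase}

\begin{algo}[One phase, started from a word vector $y\in\Ball$]\label{alg:phase}\leavevmode
\begin{enumerate}
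\item Let $\tau$ be a multiple of $\delta$ in $[f(y)+4\delta,\,f(y)+5\delta]$. Let $x$ be $(1-2\delta)y$ rounded to multiples of $2^{-L}$.
\item Compute the description of $B$ for $S(x)$.
\item For each $c\in[d]$ and each sign $\sigma\in\{\pm1\}$, run \textsc{Search}. Treat a proposal $z$ as follows.
\begin{itemize}
\item If $\sigma z_c<D/4$, reply with $-\sigma e_c$.
\item Otherwise, if $x+Bz\notin K$, reply with $B^\top s$, where $s$ is the cut at $x+Bz$.
\item Otherwise \emph{move}: replace $x$ by $x+Bz/(2\beta)$, discard $B$, and return to step 2.
\end{itemize}
\item Run \textsc{Search} once more. At $y'=x+Bz$, reply with $B^\top y'$ if $y'\notin\Ball$, and with $B^\top s(y')$ otherwise. Return the best point $y'\in\Ball$ encountered, comparing values rounded down to multiples of $\delta$.
\end{enumerate}
\end{algo}

All the increments of $x$ lie on one fixed grid, so $x$ remains a word vector.

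\begin{lemma}\label{lem:phase}
A phase makes $O(d^3)$ moves, and $\delta^2\Ball\subseteq S(x)$ throughout. Its output $y_+$ satisfies
\[
f(y_+)-f^\star\le\frac{f(y)-f^\star}{D}+3\delta .
\]
\end{lemma}

\begin{proof}
After step 1, $|x|_2\le1-\delta$ and $|x-y|_2\le3\delta$. Hence $\delta\Ball\subseteq S(x)$.

\emph{The moves.} Consider a move from $x$ to $x'=x+u/(2\beta)$, where $u=Bz$. Since $|z|_\infty\ge D/4$, the norm of $u$ with respect to $S(x)$ is at least $D/(4\Gamma)=\beta^3/4$. By convexity, $K$ contains $(1-\frac1\beta)(x+S(x))+\frac1\beta[x,x+u]$. This set is symmetric about $x'$, so
\begin{equation}\label{eq:grow}
S(x')\supseteq\Big(1-\frac1\beta\Big)S(x)+\frac1{2\beta}[-u,u].
\end{equation}

For a symmetric convex body $A$, adding the segment $[-v,v]$ multiplies the volume by at least the $A$-norm $\|v\|_A$. Indeed, every chord parallel to $v$ has length at most $2|v|_2/\|v\|_A$ before the addition, and at least $2|v|_2$ after it. So \eqref{eq:grow} gives
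\[
\frac{\mathrm{vol}\,S(x')}{\mathrm{vol}\,S(x)}\ge\Big(1-\frac1\beta\Big)^d\,\frac{\beta^2}{8}\ge\beta .
\]
Since $S(x)\subseteq\Ball$ at all times, the number $n$ of moves made so far satisfies
\[
n\le\frac{d\log(1/\delta)}{\log\beta}=O(d^3).
\]
By \eqref{eq:grow}, $S(x)$ then contains a ball about the origin of radius $(1-1/\beta)^n\delta\ge2^{-2n/\beta}\delta\ge\delta^2$. By induction on $n$, Lemma~\ref{lem:oracle} therefore applies at every execution of step 2.

\emph{When step 4 is reached, $K'\subseteq D\Cube$.} Suppose not. Then $K'$ contains a point $v$ with $|v|_\infty=D$, say with $\sigma v_c=D$. The set $Q'=\{z\in K':\sigma z_c\ge D/4\}$ contains $v/2+\Cube/2$. In the search for this $c$ and $\sigma$, every reply satisfied \eqref{eq:valid}. This contradicts Lemma~\ref{lem:search}.

\emph{The last search.} Let $z^\star\in K'$ correspond to a minimizer, and now take
\[
Q'=(1-1/D)z^\star+D^{-1}\Cube\subseteq K'.
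\]
By convexity, $f\le f^\star+(\tau-f^\star)/D$ on $x+BQ'$. The reply at $y'$ therefore satisfies \eqref{eq:valid} unless
\[
y'\in\Ball\qquad\text{and}\qquad f(y')<f^\star+\frac{\tau-f^\star}{D}+\delta .
\]
By Lemma~\ref{lem:search}, such a point is encountered. Comparing rounded values loses at most $\delta$ more. The claim follows because $\tau\le f(y)+5\delta$ and $D\ge5$.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:main}(a)}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Start from $y=0$, whose error is at most $1$, and run $n=\lceil(\lambda+1)/\log D\rceil=O(d^2)$ phases. By Lemma~\ref{lem:phase}, the final error is at most $D^{-n}+4\delta\le\epsilon$.

In total we compute $\mathrm{poly}(d)$ descriptions, each with $d^{O(p)}$ queries. We also run $\mathrm{poly}(d)$ searches. Each search makes $d^{O(p)}\lambda$ proposals, and each proposal costs $d^{O(p)}$ queries by Theorem~\ref{thm:round}. This gives $d^{O(p)}\lambda$ queries.

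At any time we hold one description, the state of one search, and $O(d)$ further words. This gives $O(d^2\lambda/p^2)$ bits.
\end{proof}

\section{Extended results: optimization from function values}\label{sec:values}

Replay needs identical answers to repeated queries. An oracle may change its subgradient at a point where $f$ is not differentiable, but it cannot change the values of $f$. We now show that values suffice.

\begin{proposition}\label{prop:values}
Let $0<\nu\le1$ and $b=\lceil\log(20d/\nu)\rceil$. A fixed map satisfying \eqref{eq:sub}, with $O(b)$-bit entries, can be evaluated deterministically with $O(db)$ function values and $O(db)$ bits beyond its input.
\end{proposition}

\begin{proof}
Let $\mu=2^{-b}$.

\emph{One variable.} Let $\phi$ be convex and $1$-Lipschitz on an interval of length $r$. Define the \emph{variation} of a subinterval as the supremum of the difference between the slopes of two chords inside it. The variation of the whole interval is at most $2$.

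Split an interval of variation $V$ into eight equal parts, with chord slopes $m_1\le\dots\le m_8$. The second part has variation at most $m_3-m_1$, and the fourth has variation at most $m_5-m_3$. These two bounds sum to at most $V$. Estimate the slopes to within $\mu$ from rounded values, and keep the part with the smaller estimated bound. Its variation is at most $V/2+2\mu$. After $b$ rounds we have an interval of length $\mu^3r$ and variation at most $6\mu$.

\emph{All variables.} Put $r_c=\mu^{5c-4}$ and $y_0=y$. For $c=1,\dots,d$, apply the procedure above to $t\mapsto f(y_{c-1}+te_c)$ on $[0,r_c]$. Let $[t_c-h_c,\,t_c+h_c]$ be the resulting interval, so that $h_c=\mu^3r_c/2$. Set $y_c=y_{c-1}+t_ce_c$. Let $s_c$ be the slope on $[t_c,t_c+h_c]$, computed to within $\mu$.

The later moves satisfy $|y_d-y_c|_2\le2r_{c+1}=4\mu^2h_c$. They therefore change the forward and backward difference quotients with step $h_ce_c$ by at most $8\mu^2\le\mu$. Let $s^*$ be any subgradient at $y_d$. Its coordinate $s^*_c$ lies between the two quotients at $y_d$. Hence $|s^*_c-s_c|\le8\mu$.

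Since $|y_d-y|_2\le2\mu$, every $y'\in\Ball$ satisfies
\[
f(y')\ge f(y)+\ip{s^*}{y'-y}-4\mu\ge f(y)+\ip s{y'-y}-4\mu-16\mu\sqrt d .
\]
This gives \eqref{eq:sub}. The output depends only on $f$ and $y$.

Each ratio $t_c/r_c$ takes $O(b)$ bits, and these ratios specify the query points. We hold $O(1)$ function values at a time, each rounded to precision $\mu^{O(d)}$. The total is $O(db)$ bits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Use the map from Proposition~\ref{prop:values} in Section~\ref{sec:opt}. There $b=O(\log(1/\epsilon))$. Evaluations of the map are never nested, so the memory grows by $O(d\log(1/\epsilon))$ bits. The number of queries grows by a factor of $O(d\log(1/\epsilon))$.

In the case $\epsilon\ge d^{-p}$, use the map with $\nu=\epsilon/2$ in the subgradient method, run to accuracy $\epsilon/2$. By \eqref{eq:sub}, this adds at most $\nu$ to the error.
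\end{proof}

\appendix
\section{A helper lemma}

The following fact is standard. We include a proof because we need the number of lookups to be independent of $L$.

\begin{lemma}\label{lem:det}
Let $A$ be an $n\times n$ word matrix, with $n\le2^L$, whose entries can be looked up repeatedly. Then $\det A$ can be computed exactly with $O(n^5)$ lookups and $O(n)$ words of workspace.
\end{lemma}

\begin{proof}
After scaling by a power of two, the entries are integers with $O(L)$ bits, so $|\det A|\le2^{O(nL)}$. The determinant is therefore determined by its residues modulo the first $O(n)$ primes larger than $2^L$. Each of these primes exceeds $n$ and has $O(L)$ bits.

Fix one such prime. For each $c\in[n]$, compute $Ae_c,A^2e_c,\dots,A^ne_c$ in turn modulo the prime, keeping two vectors at a time. Adding up the $c$-th coordinates gives $\operatorname{tr}A,\dots,\operatorname{tr}A^n$. This takes $O(n^4)$ lookups and $O(n)$ words. Newton's identities then give $\det A$ modulo the prime, since they divide only by $1,\dots,n$.

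Combine the residues one at a time by the Chinese remainder theorem. The running result has $O(nL)$ bits.
\end{proof}

\end{document}
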